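\documentclass[letterpaper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zfin}{\ZZ_{\mathrm{fin}}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\gldim}{gl\,dim}
\DeclareMathOperator{\Kdim}{K\,dim}
\DeclareMathOperator{\sdim}{s\,dim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
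\newtheorem{definition}[equation]{Definition}

\begin{document}
\title{Simple modules do not determine the global dimension of a noetherian ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The global dimension of a commutative noetherian ring is the supremum of the projective dimensions of its simple modules. Whether this holds for every left and right noetherian ring is a longstanding question. Using autoequivalences, Won identified the graded modules over a generalized Weyl algebra with a double root with the graded modules over a commutative ring with infinitely many nodes. We use a $q$-analogue of this generalized Weyl algebra to answer the question in the negative. Over any field, we construct a noetherian domain of Krull dimension $2$ and infinite global dimension whose simple left and right modules all have projective dimension at most $2$. For domains, neither occurrence of $2$ can be lowered.
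\end{abstract}

\maketitle

\section{Introduction}

We fix an arbitrary field $\kk$. Rings have an identity, modules are right modules unless we say otherwise, and \emph{noetherian} always means left and right noetherian.

By a theorem of Auslander \cite{aus}, the global dimension of any ring can be computed from its cyclic modules. For a commutative noetherian ring, localization and Nakayama's lemma reduce the computation to the simple modules. Neither tool is available for a general noetherian ring, so it is useful to name the resulting invariant.

\begin{definition}
For a ring $R$, let $\sdim R = \sup\{\pd_R S \mid S \text{ is a simple } R\text{-module}\}$.
\end{definition}

Is $\gldim R = \sdim R$ for every noetherian ring $R$? This is one of the test problems for noetherian rings collected by Goodearl and Warfield \cite[Appendix]{GW}; see also \cite[\S 7.1]{MR}. Equality can fail for rings which are noetherian on one side only, by an example of Fields \cite{fields}. For noetherian rings, the main positive results are the following.

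\begin{theorem}[Bhatwadekar \cite{bhat}, Goodearl \cite{good}, Rainwater \cite{rain}] \label{known}
Let $R$ be a noetherian ring. If $R$ has finite global dimension, or if $R$ is fully bounded, then $\gldim R = \sdim R$.
\end{theorem}

To our knowledge the general case has remained open. By Theorem~\ref{known}, a counterexample must have singularities which no simple module detects. Shaul \cite{shaul} recently showed that another expected homological property of noetherian rings, the left-right symmetry of finite self-injective dimension, is false. His rings are twisted rings of dual numbers, and our construction is of a different kind.

We work with a generalized Weyl algebra with a double root, a $\ZZ$-graded ring whose graded modules have a geometric description. Sierra \cite{sierra} found a family of commuting involutions of the category of graded modules over the first Weyl algebra. They generate a copy of $\Zfin$, the group of finite subsets of $\ZZ$ under symmetric difference. Smith \cite{smith} assembled these involutions into a commutative $\Zfin$-graded ring with the same graded modules. Won \cite{won} turned this into a general method for building rings from autoequivalences and applied it to generalized Weyl algebras $A(f)$ over $\kk[z]$. When $f$ has a double root, the commutative ring he obtained is singular.

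\begin{theorem}[Won, {\cite[\S 4.1]{won}}] \label{wonthm}
Suppose that $\kk$ is algebraically closed of characteristic zero. Then the category of finitely generated graded $A(z^2)$-modules is equivalent to the category of finitely generated $\Zfin$-graded modules over
\[ \kk[z][b_n \mid n \in \ZZ]\big/\left(b_n^2 - (z+n)^2 \mid n \in \ZZ\right). \]
\end{theorem}

This ring has nodes over every integer, although each of its graded components is a free module of rank one over the regular ring $\kk[z]$. Each integer supports two graded simple modules. If we discard one member of every pair, the singularities disappear, and the same happens if we discard the other member instead. These two operations are realized by inverting the two generators $x$ and $y$ of the generalized Weyl algebra, as in Figure~\ref{fig}. So a ring of infinite global dimension is covered by two hereditary localizations, which cannot happen for commutative rings.

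\begin{figure}[h!]
\centering
\begin{tikzpicture}[scale=1.4]
\draw[thick,<-] (-2.8,0)--(-2.1,0);
\draw[thick,->] (2.1,0)--(2.8,0);
\foreach \i in {-2,-1,0,1} {\draw[thick] (\i+0.1,0)--(\i+0.9,0);}
\foreach \i in {-2,-1,0,1,2} {\fill (\i,0.13) circle (1.3pt); \draw (\i,-0.13) circle (1.3pt);}
\end{tikzpicture}
\caption{Graded simple modules. Inverting $x$ kills the solid points and inverting $y$ kills the hollow ones.} \label{fig}
\end{figure}

We put such an algebra in a constant family over a principal ideal domain $Z$ with infinitely many primes $\pi_n$. We then invert deformations $x - \pi_n$ of $x$ for even $n$, and deformations $y - \pi_n$ of $y$ for odd $n$. Every closed fiber becomes hereditary, while the generic fiber stays singular. In commutative algebra, the singular point of the generic fiber would now be a closed point. Here it cannot give rise to a simple module, because no nonzero module is destroyed both by inverting $x$ and by inverting $y$. To treat all characteristics at once, we use a $q$-analogue of $A(z^2)$. The result is as follows.

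\begin{theorem} \label{main}
For every field $\kk$, there is a $\kk$-algebra $R$ with the following properties.
\begin{enumerate}
\item $R$ is a noetherian domain of Krull dimension $2$, and $R \cong R^{\mathrm{op}}$.
\item Every simple left or right $R$-module has projective dimension and injective dimension at most $2$.
\item $R$ has infinite global dimension.
\end{enumerate}
\end{theorem}

In Corollary~\ref{testcor}, we deduce that $R$ has a finitely generated nonprojective module whose higher $\Ext$ and $\Tor$ groups against all simple modules vanish. In Proposition~\ref{sharp}, we check that a noetherian domain with $\Kdim R \leq 1$ or $\sdim R \leq 1$ satisfies $\gldim R = \sdim R$. The bounds on Krull and projective dimension in Theorem~\ref{main} are therefore optimal for domains.

Our construction inverts infinitely many elements. It would be interesting to know whether $\gldim R = \sdim R$ for every finitely generated noetherian algebra over a field.

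The paper is arranged as follows. Section~\ref{prelims} introduces the generalized Weyl algebra that we use and collects standard facts about localization. In section~\ref{model}, we describe its graded modules by means of a commutative ring, recover from this the known fact that its global dimension is infinite, and describe its two hereditary localizations. In section~\ref{families}, we construct $R$ and prove Theorem~\ref{main}.

\section{Preliminaries} \label{prelims}

\subsection{Notation}
We write $\pd$, $\fd$, $\gldim$, and $\Kdim$ for projective, flat, global, and (Gabriel--Rentschler) Krull dimension. For a noetherian ring, the left global dimension, the right global dimension, and the supremum of the flat dimensions of all modules coincide, and $\pd M = \fd M$ when $M$ is finitely generated \cite{aus}.

The group operation of $\Zfin$ is denoted $\oplus$. If $\Lambda$ is graded by an abelian group $\Gamma$, then $\Gr(\Lambda,\Gamma)$ is the category of all graded $\Lambda$-modules with homomorphisms of degree zero. We omit $\Gamma$ when $\Gamma = \ZZ$. A graded module is projective in this category if and only if it is a projective $\Lambda$-module, so its graded and ungraded projective dimensions agree.

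\subsection{Generalized Weyl algebras} \label{gwa}
Let $q$ be an indeterminate and let $E = \kk(q)$. Let $\sigma$ be the $E$-algebra automorphism of $E[\theta^{\pm 1}]$ with $\sigma(\theta) = q\theta$, and set
\[ f = \theta - 2 + \theta^{-1} = \theta^{-1}(\theta-1)^2, \qquad f_n = \sigma^n(f) \quad (n \in \ZZ). \]
The only root of $f_n$ is the double root $q^{-n}$. Hence the $f_n$ are pairwise comaximal. Let $A$ be the $E$-algebra generated by $\theta^{\pm 1}$, $x$, and $y$ with relations
\[ x\theta = q\theta x, \qquad y\theta = q^{-1}\theta y, \qquad xy = f_0, \qquad yx = f_{-1}. \]

For a commutative noetherian domain $C$ containing $E$, write $A_C = A \otimes_E C$. This is the generalized Weyl algebra $C[\theta^{\pm 1}](\sigma, f)$ of Bavula \cite{bav}. By the basic results of \cite{bav}, it is a noetherian domain, and it is a free left $C[\theta^{\pm 1}]$-module with basis $\{1\} \cup \{x^n, y^n \mid n \geq 1\}$. It is $\ZZ$-graded with $\deg x = 1$, $\deg y = -1$, and $\deg \theta = 0$. We regard $A_C$ as a subring of the quantum torus $C[\theta^{\pm 1}][x^{\pm 1};\sigma]$ by setting $y = x^{-1}f$.

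The substitution $\theta \mapsto q\theta^{-1}$ interchanges $f_0$ and $f_{-1}$. From the relations, we see that $A_C$ has a $C$-linear automorphism $\omega$ and a $C$-linear anti-automorphism $*$ given by
\begin{equation} \label{symm}
\omega(x) = y, \quad \omega(y) = x, \quad \omega(\theta) = q\theta^{-1}, \qquad x^* = x, \quad y^* = y, \quad \theta^* = q\theta^{-1}.
\end{equation}

We will need the dimensions of the quantum torus over a field.

\begin{theorem}[{\cite{MP}, \cite[\S 7.11]{MR}}] \label{torus}
Let $L$ be a field, let $q \in L^\times$ not be a root of unity, and let $\sigma(\theta) = q\theta$. Then $L[\theta^{\pm 1}][x^{\pm 1};\sigma]$ has global dimension $1$ and Krull dimension $1$.
\end{theorem}

\subsection{Localization} \label{loc}
Let $\Lambda$ be a noetherian domain. An \emph{Ore set} in $\Lambda$ will mean a multiplicative set $T$ of nonzero elements satisfying both Ore conditions. We write $\Lambda_T$ for the ring of fractions and $M_T$ for $M \otimes_\Lambda \Lambda_T$. The following facts can be found in \cite[\S\S 2.1, 6.5, 7.4]{MR}.
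\begin{itemize}
\item $\Lambda_T$ is a noetherian domain which is flat over $\Lambda$ on both sides. Its global and Krull dimensions are at most those of $\Lambda$.
\item The elements of a module $M$ killed by some element of $T$ form a submodule. The kernel and cokernel of $M \to M_T$ are $T$-torsion, and $M_T = 0$ if and only if $M$ is $T$-torsion.
\item If every element of $T$ acts bijectively on $M$, then $M = M_T$ and $\fd_\Lambda M \leq \gldim \Lambda_T$.
\end{itemize}

The multiplicative set generated by a family of Ore sets is again an Ore set. Indeed, the equations $t'a = a't_2$ and $t''a' = a''t_1$ give $(t''t')a = a''(t_1t_2)$. So the left Ore condition passes from $t_1$ and $t_2$ to $t_1t_2$, and the same holds on the right.

\section{A generalized Weyl algebra from an autoequivalence} \label{model}

In this section, $L$ is a field containing $E$ and $D = L[\theta^{\pm 1}]$. We adapt Theorem~\ref{wonthm} to $A_L$. It is quickest to run the construction of \cite[\S 3]{won} backwards, beginning with the commutative ring and recovering $A_L$ from an autoequivalence of its graded module category.

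\subsection{The commutative ring}
Define
\[ B = \frac{D[b_n \mid n \in \ZZ]}{\left(b_n^2 - f_n \mid n \in \ZZ\right)}, \]
graded by $\Zfin$ with $D$ in degree $\emptyset$ and $\deg b_n = \{n\}$. The component $B_I$ is a free $D$-module with basis $b_I = \prod_{i \in I} b_i$. We extend $\sigma$ to $B$ by $\sigma(b_n) = b_{n+1}$.

Let $I_n = \{0, \dots, n-1\}$ for $n \geq 0$ and $I_n = \{n, \dots, -1\}$ for $n < 0$. Then
\begin{equation} \label{cocycle}
I_m \oplus I_n = \{ i + m \mid i \in I_{n-m}\}.
\end{equation}
Let $P_n$ be the free graded $B$-module with one generator in degree $I_n$. The degree shifts by singletons are the involutions of $\Gr(B,\Zfin)$. Twisting by $\sigma$ and then applying the involution at $0$ gives an autoequivalence which carries $P_n$ to $P_{n+1}$. The next proof shows that $A_L$ is the ring of homomorphisms along this orbit.

\begin{proposition} \label{equiv}
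There is an equivalence of categories $\Gr(B,\Zfin) \equiv \Gr A_L$, given by
\[ M \longmapsto \bigoplus_{n \in \ZZ} \Hom(P_n, M) = \bigoplus_{n \in \ZZ} M_{I_n}. \]
\end{proposition}

\begin{proof}
We first show that the $P_n$ generate $\Gr(B,\Zfin)$. Let $v \in M_I$ and choose $N$ with $I \subseteq \{-N, \dots, N-1\}$. The sets $J = I \oplus I_N$ and $J' = I \oplus I_{-N}$ are disjoint. Since the $f_n$ are pairwise comaximal, $b_J^2$ and $b_{J'}^2$ generate the unit ideal of $D$. Thus $v \in vb_JB + vb_{J'}B$, where $vb_J \in M_{I_N}$ and $vb_{J'} \in M_{I_{-N}}$.

So the $P_n$ form a generating set of finitely generated projective objects. By a theorem of Freyd \cite[Theorem 3.1]{mitchell}, sending $M$ to $\Hom(-,M)$ identifies $\Gr(B,\Zfin)$ with the category of additive contravariant functors from the full subcategory $\{P_n \mid n \in \ZZ\}$ to abelian groups.

In this subcategory, $\Hom(P_n,P_m) = B_{I_m \oplus I_n}$, and composition is multiplication in $B$. The elements $b_0s$ and $s^{-1}b_0$ of the skew Laurent ring $B[s^{\pm 1};\sigma]$ satisfy the relations of $x$ and $y$. Their $n$th powers are $b_{I_n}s^n$ and $b_{I_{-n}}s^{-n}$. We may therefore identify
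\[ A_L = \bigoplus_{n \in \ZZ} B_{I_n}s^n \subseteq B[s^{\pm 1};\sigma]. \]
By \eqref{cocycle}, the maps
\[ (A_L)_{n-m} \longrightarrow B_{I_m \oplus I_n}, \qquad a \longmapsto s^m a s^{-n} \]
are bijective, and they clearly respect products. A functor as above is thus the same thing as a graded $A_L$-module.
\end{proof}

The singularities of $B$ now pass to $A_L$. That a multiple root forces infinite global dimension was shown for generalized Weyl algebras over $\kk[z]$ by Stafford \cite{stafford} in the quadratic case, and by Bavula \cite{bav} and Hodges \cite{hodges} in general. We claim no novelty for the following version.

\begin{corollary} \label{singular}
There is a finitely generated $A_L$-module of infinite flat dimension.
\end{corollary}

\begin{proof}
Let $B' = D[b_0]/(b_0^2 - f)$ and let $\nn$ be the maximal ideal $(b_0, \theta - 1)$ of $B'$. Since $b_0^2 - f \in (b_0,\theta-1)^2$ in $D[b_0]$, the local ring $B'_{\nn}$ has dimension $1$ and embedding dimension $2$. It is not regular, so $\Tor_i^{B'}(B'/\nn, B'/\nn) \neq 0$ for all $i \geq 0$ by the Auslander--Buchsbaum--Serre theorem. As $B$ is a free $B'$-module,
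\[ \Tor_i^{B}(B/\nn B, B/\nn B) \cong \Tor_i^{B'}(B'/\nn, B'/\nn) \otimes_{B'} B \neq 0 \]
for all $i \geq 0$. Hence $B/\nn B$ is a finitely generated object of $\Gr(B,\Zfin)$ of infinite projective dimension. Its image under Proposition~\ref{equiv} is a finitely generated $A_L$-module of infinite projective dimension, and so of infinite flat dimension.
\end{proof}

\subsection{Two hereditary localizations}
The proof of Proposition~\ref{equiv} shows that a graded $B$-module is generated by its components in the degrees $I_N$ and $I_{-N}$ for large $N$. The same comaximality has a consequence for ungraded modules.

\begin{lemma} \label{cover}
For every $n \geq 1$, we have $x^nA + y^nA = A$. Hence no nonzero element of an $A$-module is killed both by a power of $x$ and by a power of $y$.
\end{lemma}

\begin{proof}
Take $L = E$. The right ideal contains $x^ny^n = b_{I_n}^2$ and $y^nx^n = b_{I_{-n}}^2$. These are comaximal in $D$ because $I_n$ and $I_{-n}$ are disjoint.
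\end{proof}

Every element of the quantum torus over $L$ can be written both as $ax^{-n}$ and as $x^{-n}a'$ with $a, a' \in A_L$. So the powers of $x$ form an Ore set and $A_L[x^{-1}]$ is the quantum torus. Applying $\omega$, the powers of $y$ form an Ore set and $A_L[y^{-1}] \cong A_L[x^{-1}]$. For primitive factors of $U(\mathfrak{sl}_2)$, this pair of localizations corresponds to the standard affine cover of the projective line; compare Hodges and Smith \cite{HS}.

\begin{corollary} \label{charts}
The rings $A_L[x^{-1}]$ and $A_L[y^{-1}]$ are hereditary, and $\Kdim A_L \leq 1$.
\end{corollary}

\begin{proof}
Both localizations have global and Krull dimension $1$ by Theorem~\ref{torus}. If $I \subsetneq I'$ are right ideals of $A_L$, then by Lemma~\ref{cover} the module $I'/I$ remains nonzero in at least one of the two localizations. So extension of right ideals to $A_L[x^{-1}] \times A_L[y^{-1}]$ preserves strict inclusions, which gives the bound on Krull dimension.
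\end{proof}

\section{Families of localizations} \label{families}

We now deform the two localizations of Corollary~\ref{charts} and combine them into a single ring.

\subsection{Deforming the Ore sets}
Let $C$ be a commutative noetherian domain containing $E$. For $u \in \{x,y\}$ and $\lambda \in C$, let $T_u(\lambda)$ be the multiplicative subset of $A_C$ generated by
\[ \{ q^ju - \lambda \mid j \in \ZZ \}. \]
Up to scalars, $T_u(0)$ is the set of powers of $u$.

\begin{lemma} \label{ore}
The set $T_u(\lambda)$ is an Ore set in $A_C$.
\end{lemma}

\begin{proof}
By the symmetries \eqref{symm}, it is enough to verify the left Ore condition for $T = T_x(\lambda)$. Let $U$ be the set of $a \in A_C$ such that, for every $p \in T$, there is some $p' \in T$ with $p'a \in A_Cp$. Then $U$ is closed under products. It is closed under sums since $T$ is commutative, and it contains $C[x]$. It remains to show that $U$ contains $\theta^{\pm 1}$ and $y$.

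Let $p = p(x) \in T$ and write $p_j = p(q^jx)$. Each $p_j$ belongs to $T$, and $p_j\theta^{\pm 1} = \theta^{\pm 1}p_{j \pm 1}$. Taking $j = \mp 1$ shows that $\theta^{\pm 1} \in U$. Since $y = x^{-1}(\theta - 2 + \theta^{-1})$ in the quantum torus, we also have
\[ p_{-1}p_0p_1 \, y = x^{-1}\left(\theta p_1p_2 - 2p_{-1}p_1 + \theta^{-1}p_{-2}p_{-1}\right)p. \]
All of the $p_j$ have the same constant term $c$. The expression in parentheses therefore has the form $c^2f + xa$ with $a \in A_C$. So $p_{-1}p_0p_1 \, y = (c^2y + a)p$, and $y \in U$.
\end{proof}

Over a field, the effect of these localizations on the singularities depends only on whether $\lambda$ is zero.

\begin{proposition} \label{dichotomy}
Let $L$ be a field containing $E$. Let $T \subseteq A_L$ be the Ore set generated by a family of sets $T_{u_i}(\lambda_i)$, where $u_i \in \{x,y\}$ and $\lambda_i \in L$.
\begin{enumerate}
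\item If some $\lambda_i$ is zero, then $(A_L)_T$ is hereditary.
\item If every $\lambda_i$ is nonzero, then $(A_L)_T$ has a finitely generated module of infinite flat dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) In this case $(A_L)_T$ is an Ore localization of $A_L[u_i^{-1}]$, which is hereditary by Corollary~\ref{charts}.

(2) We claim that $\fd_{A_L} N \leq 1$ for every $T$-torsion module $N$. Suppose first that $N$ is $T_{u_i}(\lambda_i)$-torsion for some $i$. Each element of $N$ is then killed by a polynomial in $L[u_i]$ with nonzero constant term, so $u_i$ acts bijectively on $N$. Hence $\fd_{A_L} N \leq \gldim A_L[u_i^{-1}] = 1$.

In general, a nonzero $T$-torsion module contains a nonzero element killed by a product of generators of $T$, and therefore a nonzero element killed by a single generator. By Lemma~\ref{ore}, it has a nonzero $T_{u_i}(\lambda_i)$-torsion submodule for some $i$. By transfinite induction, $N$ is the union of a continuous ascending chain of submodules, beginning with $0$, whose factors have flat dimension at most $1$. Since $\Tor$ commutes with direct limits, the claim follows.

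Now let $M$ be the module of Corollary~\ref{singular}, and consider the exact sequence
\[ 0 \longrightarrow N' \longrightarrow M \longrightarrow M_T \longrightarrow N'' \longrightarrow 0. \]
The modules $N'$ and $N''$ are $T$-torsion, so they have finite flat dimension over $A_L$. Hence $\fd_{A_L} M_T = \infty$. A flat resolution over $(A_L)_T$ is also a flat resolution over $A_L$, so $M_T$ has infinite flat dimension over $(A_L)_T$.
\end{proof}

\subsection{The ring $R$}
Let $t_1, t_2, \dots$ and $z$ be independent indeterminates over $E$. Set
\[ F_m = E(t_1, \dots, t_m), \qquad F = \bigcup_{m \geq 1} F_m, \qquad K = F(z), \qquad \pi_n = z - t_n. \]
Let $Z \subseteq K$ be obtained from $F[z]$ by inverting every polynomial which is divisible by none of the $\pi_n$. Then $Z$ is a principal ideal domain whose maximal ideals are the $\pi_nZ$. Evaluation at $z = t_n$ identifies $Z/\pi_nZ$ with $F$.

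\begin{definition}
Let $u_n = x$ for even $n$ and $u_n = y$ for odd $n$. Let $T \subseteq A_Z$ be the Ore set generated by the sets $T_{u_n}(\pi_n)$ for $n \geq 1$, and define
\[ R = (A_Z)_T. \]
\end{definition}

The ring $Z$ is central in $R$. We record the fibers of $R$ over $Z$.

\begin{proposition} \label{fibers}
The ring $R$ is a noetherian domain with $R \cong R^{\mathrm{op}}$ and $\Kdim R \leq 2$. Moreover:
\begin{enumerate}
\item $R/\pi_nR$ is hereditary for every $n \geq 1$.
\item $R$ has a finitely generated module of infinite flat dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
As a localization of $A_Z$, the ring $R$ is a noetherian domain. The anti-automorphism $*$ fixes each generator of $T$, so it extends to $R$. The ring $A_Z$ is a localization of the polynomial ring $A_F[z]$. By Corollary~\ref{charts} and \cite[6.5.4]{MR}, we have $\Kdim A_F[z] = \Kdim A_F + 1 \leq 2$. Thus $\Kdim R \leq 2$.

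(1) The ring $R/\pi_nR$ is the localization of $A_Z/\pi_nA_Z = A_F$ at the image of $T$. This image is generated by the sets $T_{u_i}(t_n - t_i)$ for $i \geq 1$. The parameter vanishes when $i = n$, so Proposition~\ref{dichotomy}(1) applies.

(2) We have $R \otimes_Z K = (A_K)_T$, and every $\pi_i$ is nonzero in $K$. By Proposition~\ref{dichotomy}(2), this ring has a finitely generated module $N$ of infinite flat dimension. Let $M$ be the $R$-submodule spanned by a finite generating set of $N$. Then $N = M \otimes_Z K$. A finite flat resolution of $M$ would localize to one of $N$, so $\fd_R M = \infty$.
\end{proof}

\subsection{Simple modules}
It remains to show that every simple $R$-module lives on a closed fiber. We will use the following elementary observation.

\begin{lemma} \label{eigen}
Let $L \subseteq L'$ be fields, let $\alpha$ be an endomorphism of an $L$-vector space $V$, and let $\lambda \in L'$ be transcendental over $L$. Then $\alpha \otimes 1 - 1 \otimes \lambda$ is injective on $V \otimes_L L'$.
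\end{lemma}

\begin{proof}
On $V \otimes_L L[\lambda]$, this map raises the $\lambda$-degree of each nonzero element by one, so it is injective. It remains injective after the flat base change $L[\lambda] \subseteq L'$.
\end{proof}

A finitely generated $A_Z$-module is defined using only finitely many of the $t_i$. For large $n$, its fiber at $z = t_n$ therefore behaves like its generic fiber. The only new obstacle to its survival in $R/\pi_nR$ is the inversion of $u_n$, and Lemma~\ref{cover} lets us avoid this by choosing the parity of $n$.

\begin{theorem} \label{null}
Every simple $R$-module is annihilated by $\pi_n$ for some $n \geq 1$.
\end{theorem}

\begin{proof}
Suppose that $S$ is a simple $R$-module annihilated by no $\pi_n$. Since the $\pi_n$ are central, they act bijectively on $S$. Thus $S$ is a vector space over $K$.

We first choose a cyclic $A_Z$-submodule of $S$. By Lemma~\ref{ore}, the elements of $S$ killed by a power of $x$ form an $A_Z$-submodule $S_x$. If $S_x = 0$, let $v$ be any nonzero element of $S$ and let $u = x$. Otherwise, let $v$ be a nonzero element of $S_x$ and let $u = y$. By Lemma~\ref{cover}, in both cases $u$ acts injectively on $M = vA_Z$. It then acts injectively on $M \otimes_Z K$, which we identify with $MK \subseteq S$. Localization is exact, so $M_T$ is a nonzero $R$-submodule of $S_T = S$. Therefore $M_T = S$.

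Next we descend to a smaller field. The annihilator of $v$ is a finitely generated right ideal of $A_Z$. After multiplying its generators by units of $Z$, we may assume that they lie in $A_{F_m[z]}$ for some $m$. Let $M_0$ be the quotient of $A_{F_m[z]}$ by the right ideal that they generate. Put $L = F_m(z)$ and $V = M_0 \otimes_{F_m[z]} L$. Then
\[ M \cong M_0 \otimes_{F_m[z]} Z \qquad \text{and} \qquad V \otimes_L K \cong M \otimes_Z K. \]
So $V$ is a nonzero $A_L$-submodule of $MK$. In particular, $u$ acts injectively on $V$. So do the elements $q^ju_i - \pi_i \in A_L$ with $i \leq m$ and $j \in \ZZ$, as they are units of $R$.

Choose $n > m$ with $u_n = u$. The composite $F_m[z] \to Z \to Z/\pi_nZ = F$ sends $z$ to $t_n$, which is transcendental over $F_m$. It therefore extends to a field embedding $\varphi \colon L \to F$ with image $F_m(t_n)$. Regarding $F$ as an $L$-algebra via $\varphi$, we obtain
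\[ M/M\pi_n \cong M_0 \otimes_{F_m[z]} F \cong V \otimes_L F \neq 0. \]
A generator $q^ju_i - \pi_i$ of $T$ acts on this module by the operator
\[ \beta = q^ju_i \otimes 1 - 1 \otimes (t_n - t_i). \]
We check that $\beta$ is injective. There are three cases.
\begin{itemize}
\item If $i \leq m$, then $t_n - t_i = \varphi(\pi_i)$. So $\beta = (q^ju_i - \pi_i) \otimes 1$, and $q^ju_i - \pi_i$ is injective on $V$.
\item If $i = n$, then $\beta = q^ju \otimes 1$, and $u$ is injective on $V$.
\item If $i > m$ and $i \neq n$, then $t_n - t_i$ is transcendental over $\varphi(L) = F_m(t_n)$, and Lemma~\ref{eigen} applies.
\end{itemize}

Hence every element of $T$ acts injectively on the nonzero module $M/M\pi_n$. It follows that
\[ S/S\pi_n \cong (M/M\pi_n)_T \neq 0. \]
This contradicts the fact that $\pi_n$ acts bijectively on $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{fibers}, $R$ is a noetherian domain of infinite global dimension with $R \cong R^{\mathrm{op}}$ and $\Kdim R \leq 2$. Let $S$ be a simple $R$-module. By Theorem~\ref{null}, $S$ is a module over the hereditary ring $\ol{R} = R/\pi R$, where $\pi = \pi_n$ for some $n$. Thus
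\[ \pd_R S \leq \pd_{\ol{R}} S + \pd_R \ol{R} \leq 2. \]

For the injective dimension, let $M$ be a finitely generated $R$-module and choose exact sequences
\[ 0 \to \Omega' \to Q_0 \to M \to 0, \qquad 0 \to \Omega \to Q_1 \to \Omega' \to 0 \]
with $Q_0$ and $Q_1$ free of finite rank. Since $\pi$ acts injectively on $\Omega'$, the module $\Omega/\Omega\pi$ embeds in $Q_1/Q_1\pi$. It is therefore projective over $\ol{R}$. Since $\pi$ acts injectively on $\Omega$, a free resolution of $\Omega$ reduces modulo $\pi$ to a free resolution of $\Omega/\Omega\pi$. Hence
\begin{equation} \label{extvanish}
\Ext^{i+2}_R(M,S) \cong \Ext^i_R(\Omega,S) \cong \Ext^i_{\ol{R}}(\Omega/\Omega\pi, S) = 0 \qquad \text{for all } i \geq 1.
\end{equation}
By Baer's criterion, $S$ has injective dimension at most $2$. Both bounds hold for simple left modules as well, because $R \cong R^{\mathrm{op}}$.

Finally, $\sdim R \neq \gldim R$, so Proposition~\ref{sharp} below shows that $\Kdim R = \sdim R = 2$.
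\end{proof}

Over a commutative noetherian ring, a finitely generated module is projective as soon as its first $\Ext$ or $\Tor$ group against each simple module vanishes. Over $R$, vanishing in all positive degrees is not enough.

\begin{corollary} \label{testcor}
There is a finitely generated $R$-module $\Omega$ of infinite projective dimension such that
\[ \Ext^i_R(\Omega,S) = 0 = \Tor_i^R(\Omega,S') \]
for all $i \geq 1$, all simple right modules $S$, and all simple left modules $S'$.
\end{corollary}

\begin{proof}
Let $M$ be the module of Proposition~\ref{fibers}(2) and let $\Omega$ be a second syzygy of $M$, as above. Then $\pd \Omega = \infty$. The $\Ext$ groups vanish by \eqref{extvanish}, and $\Tor_i^R(\Omega,S') \cong \Tor_{i+2}^R(M,S') = 0$ since $\pd S' \leq 2$.
\end{proof}

\subsection{Sharpness}
We conclude by checking that no domain of smaller dimension behaves like $R$. The argument is standard. Its second half is the duality argument used by Webber \cite{webber} and Chatters \cite{chatters} for hereditary noetherian rings.

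\begin{proposition} \label{sharp}
Let $\Lambda$ be a noetherian domain. If $\Kdim \Lambda \leq 1$ or $\sdim \Lambda \leq 1$, then $\gldim \Lambda = \sdim \Lambda$.
\end{proposition}

\begin{proof}
Global dimension is computed on cyclic modules \cite{aus}, and a module of finite length has projective dimension at most $\sdim \Lambda$. So it suffices to show that $\Lambda/c\Lambda$ has finite length for every nonzero $c \in \Lambda$. The factors of the chain $\Lambda \supseteq c\Lambda \supseteq c^2\Lambda \supseteq \cdots$ are all isomorphic to $\Lambda/c\Lambda$, so this holds when $\Kdim \Lambda \leq 1$.

Suppose that $\sdim \Lambda \leq 1$ and that $\Lambda/c\Lambda$ has infinite length. Repeatedly choosing maximal submodules gives an infinite chain $\Lambda = J_0 \supsetneq J_1 \supsetneq \cdots$ of right ideals containing $c$, with simple factors. Then $\pd \Lambda/J_i \leq 1$, so each $J_i$ is finitely generated projective, and hence reflexive. Let $Q$ be the quotient division ring of $\Lambda$. The duals $\{a \in Q \mid aJ_i \subseteq \Lambda\}$ then form a strictly ascending chain of submodules of the noetherian left module $\Lambda c^{-1}$, a contradiction.
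\end{proof}

\begin{thebibliography}{Won18}

\bibitem[Aus55]{aus} M.~Auslander, \emph{On the dimension of modules and algebras. III. Global dimension}, Nagoya Math. J. \textbf{9} (1955), 67--77.

\bibitem[Bav93]{bav} V.~V. Bavula, \emph{Generalized Weyl algebras and their representations}, St. Petersburg Math. J. \textbf{4} (1993), 71--92.

\bibitem[Bha76]{bhat} S.~M. Bhatwadekar, \emph{On the global dimension of some filtered algebras}, J. London Math. Soc. (2) \textbf{13} (1976), 239--248.

\bibitem[Cha71]{chatters} A.~W. Chatters, \emph{The restricted minimum condition in Noetherian hereditary rings}, J. London Math. Soc. (2) \textbf{4} (1971), 83--87.

\bibitem[Fie70]{fields} K.~L. Fields, \emph{On the global dimension of residue rings}, Pacific J. Math. \textbf{32} (1970), 345--349.

\bibitem[Goo75]{good} K.~R. Goodearl, \emph{Global dimension of differential operator rings. II}, Trans. Amer. Math. Soc. \textbf{209} (1975), 65--85.

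\bibitem[GW04]{GW} K.~R. Goodearl and R.~B. Warfield, Jr., \emph{An introduction to noncommutative Noetherian rings}, second ed., London Math. Soc. Student Texts, vol.~61, Cambridge University Press, 2004.

\bibitem[Hod93]{hodges} T.~J. Hodges, \emph{Noncommutative deformations of type-A Kleinian singularities}, J. Algebra \textbf{161} (1993), 271--290.

\bibitem[HS85]{HS} T.~J. Hodges and S.~P. Smith, \emph{Sheaves of noncommutative algebras and the Beilinson--Bernstein equivalence of categories}, Proc. Amer. Math. Soc. \textbf{93} (1985), 379--386.

\bibitem[Mit72]{mitchell} B.~Mitchell, \emph{Rings with several objects}, Advances in Math. \textbf{8} (1972), 1--161.

\bibitem[MP88]{MP} J.~C. McConnell and J.~J. Pettit, \emph{Crossed products and multiplicative analogues of Weyl algebras}, J. London Math. Soc. (2) \textbf{38} (1988), 47--55.

\bibitem[MR01]{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Graduate Studies in Mathematics, vol.~30, American Mathematical Society, 2001.

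\bibitem[Rai87]{rain} J.~Rainwater, \emph{Global dimension of fully bounded Noetherian rings}, Comm. Algebra \textbf{15} (1987), 2143--2156.

\bibitem[Sha26]{shaul} L.~Shaul, \emph{Gorenstein symmetry can fail for noetherian rings}, preprint (2026), arXiv:2611.32871.

\bibitem[Sie09]{sierra} S.~J. Sierra, \emph{Rings graded equivalent to the Weyl algebra}, J. Algebra \textbf{321} (2009), 495--531.

\bibitem[Smi11]{smith} S.~P. Smith, \emph{A quotient stack related to the Weyl algebra}, J. Algebra \textbf{345} (2011), 1--48.

\bibitem[Sta82]{stafford} J.~T. Stafford, \emph{Homological properties of the enveloping algebra $U(\mathrm{Sl}_2)$}, Math. Proc. Cambridge Philos. Soc. \textbf{91} (1982), 29--37.

\bibitem[Web70]{webber} D.~B. Webber, \emph{Ideals and modules of simple Noetherian hereditary rings}, J. Algebra \textbf{16} (1970), 239--242.

\bibitem[Won18]{won} R.~Won, \emph{The noncommutative schemes of generalized Weyl algebras}, J. Algebra \textbf{506} (2018), 322--349.

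\end{thebibliography}

\end{document}
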